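\documentclass[11pt]{article}
\usepackage[letterpaper, margin=1in]{geometry}
\usepackage{times}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amsthm, amssymb, thm-restate}
\usepackage[colorlinks, citecolor=blue, linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\one}{\mathbf{1}}

\title{The Fourier Entropy--Influence Conjecture\\ for Bounded-Read Formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}

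\begin{document}
\maketitle

\begin{abstract}
The Fourier Entropy--Influence (FEI) conjecture of Friedgut and Kalai says that the entropy of the
squared Fourier coefficients of a Boolean function is at most a constant times its total influence.
It was proved for read-once formulas by [O'Donnell and Tan, ICALP 2013] and [Chakraborty, Kulkarni,
Lokam, and Saurabh, TCS 2016]. For formulas that read each variable up to $k$ times it has been open
even at depth two, where [Arunachalam et al., STACS 2020] obtained the weaker min-entropy version.

We prove the FEI inequality for all read-$k$ formulas, of any size and depth, with constant
$\cO(\log 2k)$. The same bound holds when the leaves are halfspaces with arbitrary weights, and for
monotone read-$k$ formulas of weighted threshold gates. One step of the proof borrows the
comparison with heavier items that [Jin, Park, and Saha, 2026] used for counting knapsack solutions. We
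find one variable whose presence in the Fourier sample is cheap to predict from its
neighbors in a fixed sorted order.
\end{abstract}

\section{Introduction}
\label{sec:intro}
We study a basic question about the Fourier spectrum of a Boolean function
$f\colon\{-1,1\}^n\to\{-1,1\}$. By Parseval's identity, the numbers $\hat f(T)^2$ form a probability
distribution on the subsets of $[n]$. Its entropy and its mean size,
\[
    \bH[f]:=\sum_{T\subseteq[n]}\hat f(T)^2\ln\frac1{\hat f(T)^2}
    \qquad\text{and}\qquad
    \bI[f]:=\sum_{T\subseteq[n]}|T|\,\hat f(T)^2,
\]
are the \emph{Fourier entropy} and the \emph{total influence} of $f$. The FEI conjecture of Friedgut
and Kalai~\cite{FK96} states that $\bH[f]=\cO(\bI[f])$ for every $f$. It implies the
Kahn--Kalai--Linial theorem and the constant-error form of Mansour's conjecture on DNFs;
see~\cite{OWZ11,ACKSW20}.

For general functions, the inequality is known up to a factor $\cO(\log n)$~\cite{OWZ11}. Kelman et
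al.~\cite{KKLMS20} and Han~\cite{Han25} proved bounds that are independent of $n$ but lose other
logarithmic factors. Much of the remaining work therefore treats particular classes. O'Donnell,
Wright, and Zhou~\cite{OWZ11} proved the conjecture for symmetric functions and read-once decision
trees. O'Donnell and Tan~\cite{OT13} and Chakraborty et al.~\cite{CKLS16} proved it for read-once
formulas. Chakraborty et al.~\cite{CKKLS18} proved it for random halfspaces. Recent work
includes~\cite{GMP26,PS26} and a preprint of Shmalo~\cite{Shm26} on the Fourier entropy of threshold
functions and their compositions.\footnote{We have not been able to compare our statements with the
full text of~\cite{Shm26}. We claim no priority for a single halfspace or for compositions on
disjoint sets of variables. Our subject is formulas in which variables are shared.}

Much less is known once a variable may be read more than once. Wan, Wright, and Wu~\cite{WWW14}
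proved the inequality for read-$k$ decision trees with constant $\cO(k)$, and Shalev~\cite{Sha18}
improved this to $\cO(\sqrt k)$. Shalev proposed read-$k$ DNFs as the next case, on the way to
read-$k$ formulas. For regular read-$k$ DNFs, he proved the weaker inequality in which entropy is
replaced by min-entropy. Arunachalam et al.~\cite{ACKSW20} proved that weaker inequality for all
read-$k$ DNFs, with constant $\cO(\log k)$.

This leaves the following problem.
\begin{center}
    {\bf Question:} {\it Does the FEI conjecture hold for read-$k$ formulas, or even for read-$k$
    DNFs,\\ when $k$ is a constant?}
\end{center}

\paragraph*{Our Results.}
We show that it does, in a model that also allows weighted threshold gates. A \emph{threshold
formula} is a rooted tree whose leaves are literals or constants, and whose gates compare a
positively weighted sum of their inputs with a threshold. A node is \emph{pure} if no variable occurs
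below it both negated and unnegated. The formula is \emph{admissible} if every gate that is not pure
is an AND or an OR.

Let $\cF(k,s)$ be the class of functions $f=\Gamma(g_1,\dots,g_s)$, where
$\Gamma\colon\{0,1\}^s\to\{-1,1\}$ is arbitrary and $g_1,\dots,g_s$ are computed by admissible formulas
in which each variable labels at most $k$ leaves in total.

\begin{restatable}{theorem}{mainthm}
    \label{thm:main}
    Every $f\in\cF(k,s)$ satisfies $\bH[f]\le C\ln(2ks)\cdot\bI[f]$, where $C$ is an absolute
    constant.
\end{restatable}

There is no restriction on the size, the depth, the fan-in, the weights, or the bias of $f$. Pushing
negations to the leaves, we obtain the FEI inequality with constant $\cO(\log 2k)$ for each of the
following classes.
\begin{itemize}
    \item Read-$k$ formulas over AND, OR, and NOT. These include read-$k$ DNFs and CNFs.
    \item Read-$k$ decision trees, which are read-$2k$ formulas. This improves the constant
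        of~\cite{Sha18} exponentially.
    \item AND/OR/NOT formulas whose leaves are halfspaces, if each variable has nonzero weight in at
        most $k$ of them. An example is the set of Boolean solutions of any system $Ax\le b$ with at
        most $k$ nonzero entries per column.
    \item Monotone read-$k$ formulas of weighted threshold gates.
    \item Arbitrary Boolean functions of $k$ halfspaces.
\end{itemize}
Every function has a formula, so removing the dependence on $k$ would prove the full conjecture.
Taking $k=1$ and $s=n$ recovers the general $\cO(\log n)$ bound.

It is also enough for the hypothesis to hold one block of variables at a time.

\begin{restatable}{theorem}{blockthm}
    \label{thm:blocks}
    Suppose $[n]$ is partitioned into $q$ blocks, and every function obtained from $f$ by fixing all
    variables outside one block lies in $\cF(k,s)$. Then $\bH[f]\le\cO(\log(2qks))\cdot\bI[f]$.
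\end{restatable}

For example, let $f$ be the sign of a multilinear polynomial in which no monomial contains two
variables of the same block. Its restrictions to a block are halfspaces, so it satisfies the FEI
inequality with constant $\cO(\log 2q)$. This covers the signs of all bilinear forms.

\subsection{Technical Overview}

\paragraph*{Prior works on formulas.}
The proofs for read-once formulas handle one gate at a time and use the independence of its inputs.
A second occurrence of a variable destroys this independence. Worse, the second occurrences can make
$f$ depend on a subformula only during a very rare event. Estimates for the subformula under the
uniform distribution then say little. We therefore use only estimates that hold for \emph{every}
assignment to the variables outside a chosen set.

\paragraph*{Screening.}
Let $S$ be drawn from the distribution $\hat f^2$. Then $\Pr[j\in S]$ is the influence $\Inf_j$, the
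probability that flipping $x_j$ changes $f$. Encoding the event $j\in S$ in isolation costs about
$\Inf_j\ln(1/\Inf_j)$, and the conjecture asks us to remove the logarithm.

Suppose a set $W$ of variables \emph{screens} $j$: however the variables outside $W$ are fixed, the
influence of $j$ is at most $\rho$. Then, given $j\in S$, the sample contains another element of $W$
with probability at least $1-\rho$ (Fact~\ref{fact:witness}). If the total influence of $W$ is not
much larger than $\Inf_j$, that element is a good predictor of the event $j\in S$.

\paragraph*{Sorted windows.}
Jin, Park, and Saha~\cite{JPS26} replace a random partition of knapsack items by a single partition
read off from the sorted order. Two features make this work. First, they measure a weight
discrepancy by the number of heavier items that must be deleted to undo it, so the sizes of the
weights drop out. Second, the partition has to serve only most of the solutions. We borrow the first
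idea for one step, although we do not invoke their lemmas.

Consider first one halfspace, with weights sorted in non-increasing order. If $j$ is pivotal, the
weighted sum lies in an interval so short that deleting any one heavier item leaves it. By Erd\H{o}s's
Littlewood--Offord argument~\cite{Erd45}, the $t$ items just before $j$ screen it with
$\rho=\cO(1/\sqrt t)$. Each item belongs to only $t$ such windows, and only the first $t$ items have
no window.

\paragraph*{From a halfspace to a formula.}
Given a set of marked variables, we fix one partition of the formula into pieces with few marked
leaves each. Inside a piece, a variant of Khrapchenko's argument~\cite{Khr71} shows that few marked
variables can be influential. This is enough unless there are very many pieces, which happens when a
threshold gate has many small children. We sort those children by weight and use windows as above.
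Flipping a variable moves at most $k$ children, so its effect is undone by at most $k$ children that
are at least as heavy. The result is the Screening Lemma: most marked variables are screened, by sets
that overlap little.

\paragraph*{Choosing one variable.}
Some variables are screened only by sets of huge total influence, so we cannot sum over all
variables. But $\cF(k,s)$ is closed under restrictions, so it suffices to find \emph{one} cheap
variable, fix it, and use induction. Restricting one variable at a time is a strategy of
Han~\cite{Han25} and of Gonz\'alez, MacManus, and Pereyra~\cite{GMP26}.

To find the variable, we sort by influence, choose $m$ to maximize $m^2\,\Inf_m$, and mark the first
$m$ variables. With this choice, variables of much larger influence are rare, and variables of much
smaller influence contribute little in total. An averaging argument then yields a marked variable
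that is cheaply screened at all scales at once.

\subsection{Open Problems}
Our proof does not cover threshold gates whose inputs can cancel each other, or read-$k$ formulas
with XOR gates at arbitrary depth. Theorem~\ref{thm:blocks} covers only some polynomial threshold
functions, and we do not know how to treat all those of degree two.

\subsection{Paper Organization}
Section~\ref{sec:prelim} fixes notation and records two standard facts. Section~\ref{sec:screen}
proves the Screening Lemma, which is the only place where the structure of the formula is used.
Section~\ref{sec:entropy} derives Theorems~\ref{thm:main} and~\ref{thm:blocks} from it.

\section{Preliminaries}
\label{sec:prelim}

\paragraph{Influences.}
The input $x$ is uniform on $\{-1,1\}^n$, and $x^{\oplus j}$ is $x$ with coordinate $j$ flipped. For
a function $g$ with values in $\{0,1\}$ or $\{-1,1\}$, let
$\Inf_j(g):=\Pr[g(x)\ne g(x^{\oplus j})]$. For a real-valued $\phi$, let
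$D_j\phi:=(\phi|_{x_j=1}-\phi|_{x_j=-1})/2$. A function is \emph{unate} if it is non-decreasing or
non-increasing in each variable.

\paragraph{Spectral Sample.}
We write $S$ for a random set with $\Pr[S=T]=\hat f(T)^2$, and $H(\cdot)$ for Shannon entropy in
nats. Thus $\bH[f]=H(S)$, $\Pr[j\in S]=\Inf_j(f)$, and $\bI[f]=\sum_j\Inf_j(f)$.

\paragraph{Formulas.}
Each node $v$ computes a function $g_v$ with values in $\{0,1\}$. At a gate,
\[
    g_v=\one[Z_v\ge\theta_v],\qquad\text{where}\quad
    Z_v:=\sum_{c\text{ child of }v}w_c\,g_c\quad\text{and}\quad w_c>0.
\]
Leaves are pure, and so is every descendant of a pure node. If $v$ is pure, then $g_v$ and $Z_v$ are
unate, and flipping a variable never moves two children of $v$ in opposite directions. Replacing
variables by constants preserves admissibility, so $\cF(k,s)$ is closed under restrictions.

\paragraph{Assumptions.}
We assume that every root is a gate, by adding a one-input AND if necessary. We also assume that
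every gate that is not pure has at most two children, by splitting ANDs and ORs. Neither change
affects the leaves or admissibility.

\paragraph{Standard Facts.}
Both facts below can be found in~\cite{OD14}. The first follows from Parseval's identity, since the
influences of a unate $\pm1$-valued function are the absolute values of its degree-one coefficients.

\begin{fact}
    \label{fact:unate}
    Every unate Boolean function $g$ satisfies $\sum_j\Inf_j(g)^2\le1$.
\end{fact}

\begin{fact}[Log-Sobolev inequality~\cite{Gro75}]
    \label{fact:lsi}
    Every real function $\phi$ on a Boolean cube satisfies
    \[
        \Ent(\phi^2):=\E[\phi^2\ln\phi^2]-\E[\phi^2]\ln\E[\phi^2]\le2\sum_j\E[(D_j\phi)^2].
    \]
\end{fact}

\section{Screened Variables}
\label{sec:screen}
Throughout this section we fix $f\in\cF(k,s)$, together with the forest of $s$ formulas that defines
it. We also fix a set $M$ of $m$ \emph{marked} variables. A leaf is marked if its variable is marked,
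so there are at most $km$ marked leaves.

\begin{definition}[Screening]
    For $j\in[n]$ and $W\subseteq[n]$, let $\rho(j,W)$ be the maximum, over all assignments to the
    variables outside $W$, of the probability that $f(x)\ne f(x^{\oplus j})$ when the variables in
    $W$ are uniformly random. We allow $j\in W$.
\end{definition}

The next lemma says that most marked variables can be screened by sets of bounded overlap.

\begin{restatable}[Screening Lemma]{lemma}{screening}
    \label{lem:screening}
    For every integer $z\ge2k$, there are sets $W(j)\subseteq[n]$ for $j\in M$ such that every
    variable belongs to at most $z^{32}$ of them, and
    \[
        \sum_{j\in M}\rho(j,W(j))\le\frac{3m}{z}+7sz^{15}.
    \]
\end{restatable}

\subsection{Small Pieces \& Sorted Windows}
We need two estimates. The first bounds the marked influence of a formula with few marked leaves. It
combines Fact~\ref{fact:unate} with Khrapchenko's method~\cite{Khr71}, in the rectangle form of
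Karchmer and Wigderson~\cite{KW90}.

\begin{lemma}
    \label{lem:piece}
    If $g$ is computed by an admissible formula with at most $R$ marked leaves, then
    $\sum_{j\in M}\Inf_j(g)\le R^{3/4}$.
\end{lemma}
\begin{proof}
    We attach to nodes $v$ rectangles $A_v\times B_v$ such that $g_v=1$ on $A_v$ and $g_v=0$ on
    $B_v$. The root gets $A\times B:=g^{-1}(1)\times g^{-1}(0)$. At an AND gate that is not pure, we
    keep $A_v$ and partition $B_v$ according to the first child that equals $0$. At an OR gate that
    is not pure, we keep $B_v$ and partition $A_v$ according to the first child that equals $1$. We
    stop at pure nodes. This partitions $A\times B$ into rectangles $A_u\times B_u$, indexed by the
    maximal pure nodes $u$.

    Let $e_{u,j}:=2\Pr[x\in A_u,\ x^{\oplus j}\in B_u]$. Then $\Inf_j(g)=\sum_ue_{u,j}$. Each
    $e_{u,j}$ is at most $2\Pr[A_u]$, at most $2\Pr[B_u]$, and at most $\Inf_j(g_u)$. Since $g_u$ is
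    unate, Fact~\ref{fact:unate} gives
    \[
        \sum_{u,j}e_{u,j}^4\le\sum_u4\Pr[A_u]\Pr[B_u]\sum_j\Inf_j(g_u)^2\le4\Pr[A]\Pr[B]\le1.
    \]
    If $e_{u,j}\ne0$, then $j$ labels a leaf below $u$. So at most $R$ terms $e_{u,j}$ with $j\in M$
    are nonzero, and by H\"older's inequality their sum is at most $R^{3/4}$.
\end{proof}

The second estimate shows that a window of heavier children keeps the sum at a pure gate away from
its threshold. The children may share variables with each other and with the rest of the forest.

\begin{lemma}
    \label{lem:window}
    Let $v$ be a pure gate, and let $c_1,\dots,c_t$ be distinct children of $v$ of weight at least
    $w>0$. Suppose that for each $a\in[t]$ there is a variable $i_a$ with
    $\Inf_{i_a}(g_{c_a})\ge\eps>0$. Let $W$ contain all variables that occur below $c_1,\dots,c_t$.
    Then, for every assignment to the variables outside $W$,
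    \[
        \Pr\bigl[\theta_v-kw\le Z_v<\theta_v+kw\bigr]\le\frac{(2k+2)\sqrt k}{\eps\sqrt t}.
    \]
\end{lemma}
\begin{proof}
    Fix the assignment, and let $\Sigma$ be the event in the statement. Let $U_a$ indicate that
    flipping $i_a$ changes $g_{c_a}$, and put $U:=\sum_aU_a$. We bound $\E[U\one_\Sigma]$ from both
    sides.

    The function $U_a$ depends only on variables below $c_a$, and none of these has been fixed.
    Hence $\E[U]\ge\eps t$. Each variable occurs below at most $k$ of the $c_a$, so for each nonempty
    $T$ at most $k$ of the coefficients $\hat U_a(T)$ are nonzero. By Cauchy--Schwarz and Parseval,
    $\Var(U)\le k\sum_a\Var(U_a)\le kt$. Therefore
    \begin{equation}
        \label{eq:lower}
        \E[U\one_\Sigma]\ge\eps t\Pr[\Sigma]-\sqrt{kt}.
    \end{equation}

    For integers $-k\le b\le k$, let $u_b:=\one[Z_v\ge\theta_v+bw]$, which is a unate function of
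    the variables in $W$. Suppose that $\Sigma$ occurs and $U_a=1$. Then
    $Z_v\in[\theta_v+bw,\,\theta_v+(b+1)w)$ for some $-k\le b<k$. Because $v$ is pure, flipping $i_a$
    moves $Z_v$ by at least $w$, and so it changes $u_b$ or $u_{b+1}$. It follows that
    \[
        \E[U\one_\Sigma]\le\sum_{b=-k}^k\sum_{a=1}^t\Inf_{i_a}(u_b).
    \]
    Let $\mu_i$ be the number of indices $a$ with $i_a=i$. Then $\mu_i\le k$ and $\sum_i\mu_i=t$. By
    Cauchy--Schwarz and Fact~\ref{fact:unate}, each inner sum is at most
    $(\sum_i\mu_i^2)^{1/2}\le\sqrt{kt}$. Thus $\E[U\one_\Sigma]\le(2k+1)\sqrt{kt}$, and comparing
    with~\eqref{eq:lower} proves the lemma.
\end{proof}

\subsection{Screening Lemma}
We now partition the forest by a standard tree-cutting procedure. Given a set $K$ of gates that
contains the roots, we call its members \emph{cut nodes}. A \emph{piece} is a connected component of
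the forest after $K$ is deleted. A \emph{hole} of a piece is a cut node whose parent lies in that
piece.

\begin{fact}
    \label{fact:cut}
    For every $R\ge1$, there is such a set $K$ with $|K|\le s+2km/R$ for which every piece has at most
    $R$ marked leaves and at most one hole.
\end{fact}
\begin{proof}
    Process the nodes bottom-up. Select a node if more than $R$ marked leaves lie below it but not
    below any previously selected node. At most $km/R$ nodes are selected, and all of them are gates.
    Close the selected set under lowest common ancestors within each tree, which at most doubles its
    size. Then add the roots to obtain $K$.

    The top node of a piece was not selected, so the piece has at most $R$ marked leaves. If a piece
    had two holes, their lowest common ancestor would lie in the piece. This is impossible, because
    that ancestor belongs to $K$.
\end{proof}

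The top node of every piece is a child of a cut node. We call a piece a \emph{spoke} if it has no
hole and this cut node is pure. A spoke is the whole subtree of its top node $c$, and we identify it
with $c$. Every other piece has a hole, or hangs from a cut node with at most two children. Hence
\begin{equation}
    \label{eq:nonspokes}
    \text{at most $3|K|$ pieces are not spokes.}
\end{equation}
For a piece $Q$, let $X(Q)$ be the set of variables that label its leaves. For $\alpha\in\{0,1\}$, let
$g_Q^\alpha$ be the function computed by $Q$ when its hole, if it has one, is replaced by the constant
$\alpha$. This function is computed by an admissible formula and depends only on $X(Q)$.

\begin{claim}
    \label{claim:cases}
    If $f(x)\ne f(x^{\oplus j})$, then at least one of the following holds.
    \begin{enumerate}
        \item There are a piece $Q$ that is not a spoke and an $\alpha\in\{0,1\}$ with
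            $g_Q^\alpha(x)\ne g_Q^\alpha(x^{\oplus j})$.
        \item There is a spoke $c$, with parent $v$, such that $g_c(x)\ne g_c(x^{\oplus j})$ and
            $\theta_v-kw_c\le Z_v(x)<\theta_v+kw_c$.
    \end{enumerate}
\end{claim}
\begin{proof}
    Say that a node \emph{changes} if its values at $x$ and $x^{\oplus j}$ differ. Some root changes.
    Choose a cut node $v$ that changes while no cut node strictly below it does. Some child of $v$
    changes, and every such child is the top of a piece whose hole, if any, does not change. If one
    of these pieces is not a spoke, the first case holds.

    Otherwise all changing children of $v$ are spokes. Each contains a leaf labeled by $j$, so there
    are at most $k$ of them. Let $c$ be one of largest weight. Then
    $|Z_v(x)-Z_v(x^{\oplus j})|\le kw_c$, and exactly one of these two sums is at least $\theta_v$.
    This gives the second case.
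\end{proof}

\screening*
\begin{proof}
    Set
    \[
        \eps:=z^{-2},\qquad t:=z^{11},\qquad R:=z^{20},
    \]
    and take $K$ from Fact~\ref{fact:cut}. Since $2k\le z$, we have $|K|\le s+mz^{-19}$.

    Call a spoke $c$ \emph{active} if some variable has influence at least $\eps$ on $g_c$. At each
    pure cut node, sort the active spokes by non-increasing weight. The \emph{window} of an active
    spoke consists of the $t$ active spokes immediately before it. The first $t$ spokes in each list
    have no window. For $j\in M$, define $W(j)$ to be the union of
    \begin{itemize}
        \item the sets $X(Q)$, over all pieces $Q$ with $j\in X(Q)$, and
        \item the sets $X(c')$, over all $c'$ in the window of an active spoke $c$ with $j\in X(c)$.
    \end{itemize}

    We first bound the overlap. A piece $Q$ contributes to $W(j)$ only if $j$ occurs in $Q$ or in one
    of the $t$ active spokes that follow $Q$. This leaves at most $(t+1)R$ choices of $j\in M$. Each
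    variable occurs in at most $k$ pieces, so it belongs to at most $k(t+1)R\le z^{32}$ of the sets
    $W(j)$.

    To bound $\rho(j,W(j))$, fix the variables outside $W(j)$ and take a union bound over the events
    in Claim~\ref{claim:cases}. Only pieces that contain $j$ matter, and none of their variables has
    been fixed. We divide the events into four groups and sum each group over $j\in M$. Every bound
    below holds for all choices of the fixed variables.
    \begin{enumerate}
        \item \textbf{Pieces that are not spokes.} The event for $(Q,\alpha)$ has probability
            $\Inf_j(g_Q^\alpha)$. By Lemma~\ref{lem:piece} and~\eqref{eq:nonspokes}, the total is at
            most $6|K|R^{3/4}=6|K|z^{15}$.
        \item \textbf{Spokes with $\Inf_j(g_c)<\eps$.} The event has probability less than $\eps$.
            There are at most $km$ pairs $(c,j)$ with $j\in M\cap X(c)$, so the total is at most
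            $\eps km\le m/(2z)$.
        \item \textbf{Spokes with $\Inf_j(g_c)\ge\eps$ and no window.} These spokes are active, so
            there are at most $t|K|$ of them. Each $g_c$ is unate, so by Fact~\ref{fact:unate} at most
            $\eps^{-2}$ variables $j$ qualify for each $c$. The total is at most
            $t|K|\eps^{-2}=|K|z^{15}$.
        \item \textbf{Spokes with $\Inf_j(g_c)\ge\eps$ and a window.} Apply Lemma~\ref{lem:window} to
            the window of $c$, with $w=w_c$ and $W=W(j)$. The total is at most
            \[
                km\cdot\frac{(2k+2)\sqrt k}{\eps\sqrt t}\le4k^{5/2}z^{-7/2}\,m\le\frac mz.
            \]
    \end{enumerate}
    Adding the four groups and using $z\ge2$, we obtain
    \[
        \sum_{j\in M}\rho(j,W(j))\le7sz^{15}+\frac{7m}{z^4}+\frac{3m}{2z}\le7sz^{15}+\frac{3m}z.
        \qedhere
    \]
\end{proof}

\section{The Entropy Bound}
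\label{sec:entropy}
We now turn screening into a bound on entropy. We first relate the spectral sample to restrictions
of $f$. We then reduce both theorems to a statement about a single variable, which is proved in the
last subsection.

\subsection{Restrictions and the Spectral Sample}

\begin{fact}
    \label{fact:witness}
    For all $j$ and $W$,
    \[
        \Pr\bigl[j\in S\text{ and }S\cap(W\setminus\{j\})=\varnothing\bigr]\le\rho(j,W)\cdot\Inf_j(f).
    \]
\end{fact}
\begin{proof}
    Let $\E_W$ denote averaging over the variables in $W$. By Parseval's identity, the left side
    equals $\E[(\E_WD_jf)^2]$. The function $|D_jf|$ is the indicator of
    $f(x)\ne f(x^{\oplus j})$, so $\E_W|D_jf|\le\rho(j,W)$ everywhere. Hence
    $\E[(\E_WD_jf)^2]\le\rho(j,W)\,\E|D_jf|=\rho(j,W)\,\Inf_j(f)$.
\end{proof}

For a partition $[n]=A\sqcup B$ and a uniformly random $y\in\{-1,1\}^B$, let $f_y$ be the function on
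$A$ obtained by fixing $x_B=y$. From the definition of influence,
\begin{equation}
    \label{eq:restrict}
    \E_y\,\bI[f_y]=\sum_{i\in A}\Inf_i(f).
\end{equation}
The next lemma is a form of the restriction step in~\cite{Han25,GMP26}. We include its short proof.

\begin{lemma}
    \label{lem:restrict}
    $H(S\cap A)\le\E_y\,\bH[f_y]+2\sum_{i\in B}\Inf_i(f)$.
\end{lemma}
\begin{proof}
    For $T\subseteq A$, let $\phi_T(y):=\hat f_y(T)=\sum_{T'\subseteq B}\hat f(T\cup T')\prod_{i\in T'}y_i$.
    By Parseval's identity, $\E[\phi_T^2]=\Pr[S\cap A=T]$, and
    $\sum_T\E[(D_i\phi_T)^2]=\Inf_i(f)$ for each $i\in B$. Thus Fact~\ref{fact:lsi} gives
    \[
        H(S\cap A)-\E_y\,\bH[f_y]=\sum_{T\subseteq A}\Ent(\phi_T^2)\le2\sum_{i\in B}\Inf_i(f).\qedhere
    \]
\end{proof}

\subsection{The Induction}
Write $S_j$ for the indicator of $j\in S$. Each step of the induction uses the following lemma.

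\begin{restatable}[One-Variable Lemma]{lemma}{onevariable}
    \label{lem:one}
    There is an absolute constant $C_0$ such that every nonconstant $f\in\cF(k,s)$ has a variable $j$
    with
    \[
        H\bigl(S_j\mid S\setminus\{j\}\bigr)\le C_0\ln(2ks)\cdot\Inf_j(f).
    \]
\end{restatable}

\mainthm*
\begin{proof}
    Let $\kappa:=C_0\ln(2ks)+2$. We prove $\bH[f]\le\kappa\,\bI[f]$ by induction on $n$. A constant
    function has zero entropy. Otherwise, take $j$ from Lemma~\ref{lem:one}, and apply
    Lemma~\ref{lem:restrict} with $B=\{j\}$. By the chain rule,
    \[
        \bH[f]=H(S\setminus\{j\})+H\bigl(S_j\mid S\setminus\{j\}\bigr)
        \le\E_y\,\bH[f_y]+\kappa\,\Inf_j(f).
    \]
    Both restrictions $f_y$ lie in $\cF(k,s)$ and have $n-1$ variables. By the induction hypothesis
    and~\eqref{eq:restrict}, the right side is at most $\kappa\,\bI[f]$. Since $\ln(2ks)\ge\ln2$, we
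    may take $C=C_0+3$.
\end{proof}

\blockthm*
\begin{proof}
    With $\kappa$ as above, we prove $\bH[f]\le(\kappa+2\lceil\log_2q\rceil)\,\bI[f]$ by induction on
    $q$. The case $q=1$ was just shown. For $q\ge2$, write $[n]=A\sqcup B$, where each side is a union
    of at most $\lceil q/2\rceil$ blocks. Let $y$ and $y'$ be uniformly random assignments to $B$ and
    to $A$, respectively. Subadditivity of entropy and two applications of Lemma~\ref{lem:restrict}
    give
    \[
        \bH[f]\le H(S\cap A)+H(S\cap B)\le\E_y\,\bH[f_y]+\E_{y'}\,\bH[f_{y'}]+2\,\bI[f].
    \]
    The restrictions $f_y$ and $f_{y'}$ satisfy the hypothesis with at most $\lceil q/2\rceil$ blocks,
    and $\lceil\log_2\lceil q/2\rceil\rceil=\lceil\log_2q\rceil-1$. The induction hypothesis
    and~\eqref{eq:restrict} complete the proof.
\end{proof}

\subsection{One-Variable Lemma}
Fix a nonconstant $f\in\cF(k,s)$, and abbreviate $\Inf_i:=\Inf_i(f)$. Renumber the variables so that
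$\Inf_1\ge\dots\ge\Inf_n$. Choose $m\in[n]$ to maximize $m^2\,\Inf_m$. Mark the set $M:=[m]$, and let
$\tau:=\Inf_m>0$. Then
\begin{equation}
    \label{eq:profile}
    \Inf_j\ge\tau\quad\text{for all }j\in M,
    \qquad\text{and}\qquad
    \Inf_i\le\tau\,(m/i)^2\quad\text{for all }i\in[n].
\end{equation}
Give variable $i$ the \emph{mass} $\omega_i:=(m/i)^{1/2}$ if $i\le m$, and $\omega_i:=(m/i)^2$ if
$i>m$. Let $\omega(W):=\sum_{i\in W}\omega_i$.

\begin{fact}
    \label{fact:mass}
    We have $\omega([n])\le3m$ and $\bI[f]\le2\tau m^2$. Moreover, every $W\subseteq[n]$ satisfies
    \[
        \Pr[S\cap W\ne\varnothing]\le\tau\bigl(\omega(W)+\omega(W)^4\bigr).
    \]
\end{fact}
\begin{proof}
    The first bound follows from $\sum_{i\le m}i^{-1/2}\le2\sqrt m$ and $\sum_{i>m}i^{-2}\le1/m$. The
    second follows by summing~\eqref{eq:profile}. For the third, \eqref{eq:profile} gives
    $\Inf_i\le\tau(\omega_i+\omega_i^4)$. Now take a union bound over $i\in W$, and use
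    $\sum_{i\in W}\omega_i^4\le\omega(W)^4$.
\end{proof}

We apply the Screening Lemma at the scales
\[
    z_0:=400ks,\qquad z_{a+1}:=z_a^2.
\]
Let $b\ge0$ be the least index with $z_b^{17}>m$.

\begin{claim}
    \label{claim:good}
    There are a variable $j\in M$ and sets $W_0,\dots,W_b$, with $W_b=[n]$, such that
    \begin{enumerate}
        \item $\rho(j,W_a)\le z_a^{-1/2}$ for all $0\le a<b$, and
        \item $\Pr[S\cap W_a\ne\varnothing]\le z_a^{133}\,\Inf_j$ for all $0\le a\le b$.
    \end{enumerate}
\end{claim}
\begin{proof}
    For each $a<b$, let $W_a(j)$, $j\in M$, be the sets from Lemma~\ref{lem:screening} with $z=z_a$.
    Since $m\ge z_a^{17}\ge sz_a^{16}$, that lemma and Fact~\ref{fact:mass} give
    \[
        \sum_{j\in M}\rho(j,W_a(j))\le\frac{10m}{z_a}
        \qquad\text{and}\qquad
        \sum_{j\in M}\omega(W_a(j))\le z_a^{32}\cdot3m.
    \]
    Call $j\in M$ \emph{bad at scale $a$} if $\rho(j,W_a(j))>z_a^{-1/2}$ or
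    $\omega(W_a(j))>z_a^{33}$. By Markov's inequality, the fraction of $M$ that is bad at scale $a$ is
    at most $10z_a^{-1/2}+3z_a^{-1}\le11z_a^{-1/2}$. Since
    \[
        \sum_{a\ge0}11z_a^{-1/2}\le11\bigl(20^{-1}+20^{-2}+20^{-4}+\cdots\bigr)<1,
    \]
    some $j\in M$ is bad at no scale. Fix this $j$, and put $W_a:=W_a(j)$ for $a<b$. The first
    property holds by construction.

    For $a<b$, Fact~\ref{fact:mass} bounds $\Pr[S\cap W_a\ne\varnothing]$ by $2\tau z_a^{132}$. For
    $a=b$, the probability is at most $\bI[f]\le2\tau m^2\le2\tau z_b^{34}$. As $\tau\le\Inf_j$, the
    second property follows in both cases.
\end{proof}

It remains to predict $S_j$ from the first of these sets that meets the rest of the sample.

\onevariable*
\begin{proof}
    Take $j$ and $W_0,\dots,W_b$ from Claim~\ref{claim:good}. Let $Y$ be the least $a$ for which
    $S\cap(W_a\setminus\{j\})\ne\varnothing$. If there is no such $a$, set $Y:=\infty$; this happens
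    exactly when $S\subseteq\{j\}$. Let
    \[
        P_a:=\Pr[Y=a]\qquad\text{and}\qquad p_a:=\Pr[j\in S,\ Y=a].
    \]
    The variable $Y$ is a function of $S\setminus\{j\}$, and a bit with mean $u$ has entropy at most
    $u\ln(e/u)$. Therefore
    \begin{equation}
        \label{eq:predict}
        H\bigl(S_j\mid S\setminus\{j\}\bigr)\le H(S_j\mid Y)
        \le\sum_{a\in\{0,\dots,b,\infty\}}p_a\ln\frac{eP_a}{p_a},
    \end{equation}
    where terms with $p_a=0$ are omitted.

    For $a=\infty$, we have $p_\infty=\hat f(\{j\})^2\le\Inf_j^2$ and $P_\infty\le1$. Since
    $p\ln(e/p)\le2\sqrt p$ on $(0,1]$, this term is at most $2\,\Inf_j$.

    For $0\le a\le b$, write $p_a=\beta_a\,\Inf_j$, so that $\beta_a\le1$. If $Y=a\ge1$, then $S$
    avoids $W_{a-1}\setminus\{j\}$. By Fact~\ref{fact:witness} and Claim~\ref{claim:good},
    \[
        \beta_a\le z_{a-1}^{-1/2}=z_a^{-1/4}\qquad\text{for }1\le a\le b.
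    \]
    The claim also gives $P_a\le z_a^{133}\,\Inf_j$. So the term of index $a$ in~\eqref{eq:predict} is
    at most $\Inf_j\cdot\beta_a\ln(ez_a^{133}/\beta_a)$, and this expression is increasing in
    $\beta_a\in(0,1]$. Substituting the bounds on $\beta_a$ yields
    \[
        \frac{H\bigl(S_j\mid S\setminus\{j\}\bigr)}{\Inf_j}
        \le2+(1+133\ln z_0)+\sum_{a\ge1}z_a^{-1/4}\,(1+134\ln z_a).
    \]
    Because $z_a\ge400^{2^a}$, the last sum is bounded by an absolute constant. Because $z_0=400ks$,
    the right side is $\cO(\ln(2ks))$, as required.
\end{proof}

\end{document}
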